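\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bas}{\mathcal{B}}
\newcommand{\arr}{\longrightarrow}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Conformal dimension and rigidity of Smale spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an Anosov diffeomorphism is topologically conjugate to an
infra-nilmanifold automorphism if one open subset of one unstable leaf has
conformal dimension equal to its topological dimension. Transitivity and global
product structure are not assumed, and there is no condition on the stable
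leaves.

This is a case of a rigidity theorem for connected and locally connected Smale
spaces, which also covers leaves quasisymmetric to Loewner spaces. As a
corollary, no leaf of such a Smale space is locally quasisymmetric to the
Menger sponge or to the boundary of a Bourdon building.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The stable and unstable holonomies of a Smale space, together with the dynamics,
generate two groupoids. V.~Nekrashevych~\cite{N1} showed that they are
hyperbolic and dual to each other. In particular, every leaf is the punctured
boundary of a Gromov hyperbolic Cayley graph, so it has a canonical
quasisymmetric structure. Analytic conditions on the boundary can force a
hyperbolic group to be Kleinian~\cite{BK}, and can force an expanding Thurston
map to be rational or affine~\cite{HP}. We prove a theorem of this kind for
Smale spaces.

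The problem behind it is the conjecture, going back to~\cite{Sm,Fr}, that every
Anosov diffeomorphism of a closed connected manifold is topologically conjugate
to a hyperbolic automorphism of an infra-nilmanifold. Nekrashevych~\cite{N2}
asks in addition whether every connected and locally connected Smale space is
conjugate to an Anosov diffeomorphism. The conjecture is known in codimension
one~\cite{Fr,New}, on infra-nilmanifolds~\cite{Man}, for pinched
spectrum~\cite{BM}, and in the presence of a polynomial global product
structure~\cite{Ham}. The theorems on codimension one and on pinching are
extended to Smale spaces in~\cite{N2}. There are also results for
diffeomorphisms that are uniformly quasiconformal along both
foliations~\cite{KS,Sad}, and for holomorphic ones of complex codimension
one~\cite{Zh}.

Pinching and quasiconformality are restrictions on the rates of expansion along
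all orbits. The hypotheses in Theorem~\ref{th:main} and in the first three
cases of Theorem~\ref{th:cases} below concern only the shape of an arbitrarily
small piece of one leaf.

\subsection{Main definitions and results}

The unstable leaves of a Smale space $(X,f)$ carry a natural metric which $f$
multiplies by a constant, see~\ref{ss:metrics}. We denote by $\osc(v;A)$ the
diameter of $v(A)$, and by $B(x,r)$ an open ball.

\begin{defi}
Let $v$ be a real function on a subset $A$ of a leaf. For $p,\delta>0$ put
\[
E^p_\delta(v;A)=\sup_Z\sum_{z\in Z}\osc\bigl(v;A\cap B(z,\delta)\bigr)^p,
\qquad V_p(v;A)=\sup_{\delta>0}E^p_\delta(v;A),
\]
where $Z$ runs through the $\delta$-separated subsets of $A$. We say that $v$
is a \emph{$V_p$-function} on $A$ if it is continuous and $V_p(v;A)<\infty$.
\end{defi}

\begin{defi}
Let $O$ be a non-empty open subset of a leaf. Denote by $p_0(O)$ the infimum of
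the numbers $p$ such that some ball in $O$ has a non-constant $V_p$-function.
Denote by $p_1(O)$ the infimum of the numbers $p$ such that the points of some
ball in $O$ are separated by the $V_p$-functions on it.
\end{defi}

These are local versions of the critical exponents of $\ell^p$-cohomology
studied by M.~Bourdon and B.~Kleiner~\cite{BoK2}. Our main result is the
following.

\begin{theorem}\label{th:main}
Let $(X,f)$ be a Smale space such that $X$ is connected and locally connected.
If $p_0(O)=p_1(O)$ for some non-empty open subset $O$ of an unstable leaf, then
$(X,f)$ is topologically conjugate to a hyperbolic infra-nilmanifold
automorphism.
\end{theorem}

We use the following version of P.~Pansu's \emph{conformal
dimension}~\cite{Pan}: it is the infimum of the numbers $Q$ such that the space
embeds quasisymmetrically into an Ahlfors $Q$-regular space. The infimum need
not be attained.

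\begin{theorem}\label{th:cases}
Let $(X,f)$ be a connected and locally connected Smale space, and let $O$ be a
non-empty open subset of an unstable leaf. Each of the following conditions
implies that $(X,f)$ is topologically conjugate to a hyperbolic
infra-nilmanifold automorphism.
\begin{enumerate}
\item $O$ is a topological $d$-manifold of conformal dimension $d\ge1$.
\item $O$ has conformal dimension $1$.
\item $O$ is quasisymmetric to an open subset of a complete Ahlfors
$Q$-regular $Q$-Loewner space, $Q>1$.
\item $f$ is a $C^1$ Anosov diffeomorphism, $O$ is a disc of dimension $d$, and
\[
\lim_{n\to\infty}\frac1n\log\int_O\bigl|\det Df^n|_{E^u}\bigr|\cdot
\bigl\|(Df^n|_{E^u})^{-1}\bigr\|^d\,d\mathrm{vol}=0.
\]
\end{enumerate}
\end{theorem}

Case (3) includes the Carnot groups and the boundaries of rank one symmetric
spaces of dimension at least three. The integrand in (4) is the conformal
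distortion of $f^n$ along the leaf. Only its average is restricted.

\begin{corollary}\label{cor:fractal}
No non-empty open subset of a leaf of a connected and locally connected Smale
space is quasisymmetric to an open subset of the standard Sierpi\'nski carpet,
of the standard Menger sponge, or of the boundary of a thick Bourdon building.
\end{corollary}

We do not prove the full conjecture. The equality $p_0=p_1$ is a condition of
isotropy, and it fails for a toral automorphism whose unstable eigenvalues have
different moduli.

\subsection{Structure of the paper}

Section~\ref{s:prelim} collects standard facts about Smale spaces. In
Section~\ref{s:variation} we derive from the hypothesis a family of cutoff
functions and an inequality of Morrey type.

The main step is Section~\ref{s:extension}. A stable holonomy preserves a
measure and is uniformly bi-Lipschitz on small scales. We deduce that it cannot
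stretch a ball into a long thin set, and then that holonomies extend to whole
leaves. The passage from small to large scales is modelled on the theory of
J.~Heinonen and P.~Koskela~\cite{HK}.

In Section~\ref{s:splitting} we construct a covering of $X$ by a direct product
and show that its deck group has polynomial growth. This is the scheme
of~\cite{BM,N2}. Section~\ref{s:examples} contains the proofs of
Theorem~\ref{th:cases} and Corollary~\ref{cor:fractal}.

\section{Technical preliminaries}\label{s:prelim}

Throughout, $(X,f)$ is a connected and locally connected Smale space,
see~\cite{Ru,N2}. It may have wandering points. Its leaves $W^u(x)$ and
$W^s(x)$ carry their intrinsic topology, and $|x-y|$ is distance inside a leaf.
Balls in unstable leaves are denoted $B(x,r)$, and balls in stable leaves
$B^s(x,r)$. The letters $c$ and $C$ denote positive constants which may change
from line to line.

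\subsection{Metrics on the leaves}\label{ss:metrics}

Fix a small $\epsilon>0$. For $y\in W^u(x)$ let $\ell(x,y)$ be the supremum of
the numbers $n$ such that $f^k(x)$ and $f^k(y)$ are $\epsilon$-close in $X$ for
all $k\le n$. This is a log-scale compatible with the local product structure,
see~\cite{Fried}, \cite[Section~5.4]{N1}, and \cite[Section~2]{N2}. If
$\lambda>1$ is close to $1$, then the infimum of
$\sum\lambda^{-\ell(x_i,x_{i+1})}$ over all chains from $x$ to $y$ is a metric
comparable with $\lambda^{-\ell}$, and $f$ multiplies it by $\lambda$.

Since $X$ is compact and locally connected, any two sufficiently close points
of a leaf are joined in the leaf by a path of diameter at most $1$. Applying
powers of $f$, we see that the infimum of the diameters of paths from $x$ to
$y$ is comparable with the distance between them. We take this infimum as
$|x-y|$. The stable leaves are treated in the same way, with the same
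$\lambda$. The metrics have the following properties.

\begin{itemize}
\item[(M1)] The map $f$ multiplies unstable distances by $\lambda$ and stable
distances by $\lambda^{-1}$. Balls are path connected and relatively compact.

\item[(M2)] There is $D>1$ such that, for $\delta\le r$, a $\delta$-separated
subset of a stable or unstable ball of radius $r$ has at most $C(r/\delta)^D$
points.

\item[(M3)] There are $\epsilon_0\in(0,1)$ and $L\ge2$ such that for
$rs\le\epsilon_0$ the local product structure, conjugated by a suitable power
of $f$, gives an open embedding
\[
B(x,r)\times B^s(x,s)\arr X,\qquad (y,z)\mapsto\pi_{x,z}(y)\in W^s(y)\cap W^u(z).
\]
It satisfies $|\pi_{x,z}(y)-\pi_{x,z'}(y)|\le L|z-z'|$. If
$r|x-z|\le\epsilon_0$, then $\pi_{x,z}$ is an $L$-bi-Lipschitz homeomorphism of
$B(x,r)$ onto an open subset of $W^u(z)$ containing $B(z,r/L)$.
\end{itemize}

Properties (M2) and (M3) hold at one scale by compactness, and at all scales by
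(M1). We often use two consequences of (M2). First, any two points of a
connected set of diameter at most $r$ are joined inside it by a chain of at
most $C(r/\delta)^D$ steps of size less than $\delta$. Second, a
$\delta$-separated set is a union of $M\delta$-separated sets whose number
depends only on $M$.

\subsection{Holonomies}

\begin{defi}
Let $\Omega$ be an open subset of an unstable leaf. A continuous map $h$ from
$\Omega$ to an unstable leaf is a \emph{holonomy} if for every $y\in\Omega$ we
have $h(y)\in W^s(y)$, and $h=\pi_{y,h(y)}$ near $y$. Its \emph{displacement}
is $\sup_y|y-h(y)|$.
\end{defi}

The maps $\pi_{x,z}$ are holonomies. So are compositions of holonomies and
their conjugates by powers of $f$. The set where two holonomies agree is open
and closed. Hence \emph{a holonomy on a connected set is determined by its
value at one point}. In particular, $h=\pi_{y,h(y)}$ on every ball
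$B(y,r)\subset\Omega$ such that $r|y-h(y)|\le\epsilon_0$.

\subsection{The basin of an attractor}\label{ss:basin}

Let $O$ be an unstable ball with more than one point. We recall some
consequences of the spectral decomposition theorem, see~\cite{Ru,Put}. The
attractors of $f$ are unions of unstable leaves. The basin of an attractor is
open and is the union of the stable leaves of its points. The union of the
basins is dense in $X$, hence it is dense in every unstable leaf. After
shrinking $O$, we may therefore assume that it lies in the basin $\bas$ of one
attractor $\Lambda$.

Every stable leaf meeting a mixing component of $\Lambda$ is dense in that
component. So for every $x\in\bas$ some leaf $W^s(f^k(x))$ meets $O$, and we
get:

\begin{itemize}
\item[(B1)] Every point of $\bas$ has a neighborhood in its unstable leaf which
is bi-Lipschitz homeomorphic to an open subset of $O$.
\end{itemize}

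Let $\Delta(x)\in[0,\infty]$ be the distance from $x$ to
$W^u(x)\setminus\bas$. It is $1$-Lipschitz on the leaves where it is finite,
and $\Delta(f(x))=\lambda\Delta(x)$. If $x_n\to x\notin\bas$, then $W^s(x)$ is
disjoint from $\bas$ and meets $B(x_n,1/2)$ for large $n$. Hence:

\begin{itemize}
\item[(B2)] The closure of $\{x:\Delta(x)\ge1\}$ is a compact subset of $\bas$.
\end{itemize}

The unstable leaves of $\Lambda$ carry the Ruelle--Sullivan measures~\cite{RS}.
They are locally finite, positive on open sets, and invariant under holonomies.
The map $f$ multiplies them by $\lambda^H$, where $H\log\lambda>0$ is the
entropy of $\Lambda$. Pulling them back by holonomies, we get measures $\mu$
with the same properties on all sets $W^u(x)\cap\bas$.

\begin{itemize}
\item[(B3)] If $\Delta(x)\ge2r$, then $cr^H\le\mu(B(x,r))\le Cr^H$.
\end{itemize}

Indeed, we may assume that $1\le r<\lambda$. Then $\Delta\ge1$ on the ball, and
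the bounds follow from (B2), (M3), and (M2).

Put $A=4L^2$. We call a ball $B(x,r)$ \emph{deep} if $r$ is an integer power of
$\lambda$ and $\Delta(x)\ge2Ar$.

\begin{lemma}\label{l:chain}
Suppose that $0<\Delta(w)<\infty$. There is a sequence of deep balls
$B(w_i,r_i)$, $i\ge0$, such that $w_0=w$, consecutive balls intersect, $w_i$
converges to a point outside $\bas$, and
\[
\Delta(w_i)\le12A\lambda r_i,\qquad
\sum_i r_i^\gamma\le C_\gamma\Delta(w)^\gamma\quad\text{for every }\gamma>0.
\]
\end{lemma}

\begin{proof}
Put $y_0=w$. Given $y_j$, join it to the complement of $\bas$ by a path in
$B(y_j,2\Delta(y_j))$. Stop the path at the first point $y_{j+1}$ such that
$\Delta(y_{j+1})=\Delta(y_j)/2$. Along it we have
$\Delta(y_j)/2\le\Delta\le3\Delta(y_j)$.

Let $r$ be the largest power of $\lambda$ not exceeding $\Delta(y_j)/(4A)$. By
(M2), we can pass from $B(y_j,r)$ to a ball containing $y_{j+1}$ through a
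bounded number of balls of radius $r$ centered on the path. Concatenate these
chains over all $j$.
\end{proof}

\section{Functions of bounded variation}\label{s:variation}

\subsection{Elementary properties}

The following properties hold for arbitrary real functions.

\begin{itemize}
\item[(E1)] If the sets $F_i\subset F$ are at distance at least $\delta$ from
each other, then $\sum_iE^p_\delta(v;F_i)\le E^p_\delta(v;F)$.
\item[(E2)] If $g:F'\arr F$ is an $M$-bi-Lipschitz embedding and
$M\delta\le\delta'\le\lambda M\delta$, then
$E^p_\delta(v\circ g;F')\le C_ME^p_{\delta'}(v;F)$.
\item[(E3)] If $F$ is connected, then $\osc(v;F)\le E^1_\delta(v;F)$.
\end{itemize}

For (E2), split the image of a $\delta$-separated set into a bounded number of
$\delta'$-separated sets. For (E3), join two points by a chain of distinct
balls centered in a maximal $\delta$-separated set. Note also that
$E^p_{\lambda\delta}(v\circ f^{-1};f(F))=E^p_\delta(v;F)$.

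If $v$ is a uniformly continuous $V_q$-function on $F$ and $p>q$, then
\begin{equation}\label{eq:decay}
E^p_\delta(v;F)\le V_q(v;F)\,\sup_z\osc(v;F\cap B(z,\delta))^{p-q}\to0
\qquad\text{as }\delta\to0.
\end{equation}
Together with (E3), this gives $p_0\ge1$. Lipschitz functions show that
$p_1\le D$.

The $V_p$-functions on a compact set form an algebra. If they separate points,
then they are dense among continuous functions by the Stone--Weierstrass
theorem. Compositions of $V_p$-functions with Lipschitz functions are again
$V_p$-functions, and $V_p(\max(v,w))\le V_p(v)+V_p(w)$.

Theorem~\ref{th:main} follows from the next statement. We take
$q<p_0=p_1<p$ close to each other, and replace $O$ by a ball on which (a)
holds.

\begin{theorem}\label{th:quant}
Let $O$ be an unstable ball with more than one point, and let $0<q<p$. Put
$\kappa=D(p/q-1)$, and suppose that
\begin{itemize}
\item[(a)] the $V_p$-functions on $O$ separate its points;
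\item[(b)] every $V_q$-function on a ball contained in $O$ is constant;
\item[(c)] $\kappa(D-1)<1$.
\end{itemize}
Then $(X,f)$ is topologically conjugate to a hyperbolic infra-nilmanifold
automorphism.
\end{theorem}

We assume (a)--(c) until the end of Section~\ref{s:splitting}, and write
$E_\delta$ for $E^p_\delta$. The conditions pass to smaller balls, so we may
use~\ref{ss:basin}. By (B1), the $V_p$-functions separate points near every
point of $\bas$, and every $V_q$-function on an unstable ball in $\bas$ is
constant.

\subsection{Cutoff functions}

\begin{proposition}\label{pr:cutoff}
There is $C$ with the following property. If $\Delta(x)\ge2r$, then there is a
function $u$ on $W^u(x)$ equal to $1$ on $B(x,r)$ and to $0$ outside $B(x,2r)$,
such that $V_p(u;W^u(x))\le C$.
\end{proposition}

\begin{proof}
We may assume that $1\le r<\lambda$. Let $y\in\bas$. By approximation and
truncation, there is a $V_p$-function $W^u(y)\arr[0,1]$ which equals $1$ near
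$y$ and has arbitrarily small support. Composing it with the maps from (M3), we
get such functions, with uniform bounds, for all points of a neighborhood of
$y$ in $X$.

By (B2), there are thus $c$ and $C$ such that for every $y$ with
$\Delta(y)\ge1$ some function $u_y:W^u(y)\arr[0,1]$ equals $1$ on $B(y,c)$,
vanishes outside $B(y,1)$, and has $V_p(u_y)\le C$. Take the maximum of the
functions $u_y$ over a maximal $c$-separated subset of $B(x,r)$. This subset
has bounded size by (M2).
\end{proof}

\subsection{An inequality of Morrey type}

Discrete inequalities of the following kind, and the comparison of their
constants with energies of cutoff functions, play a central role in~\cite{Kig}.

\begin{proposition}\label{pr:morrey}
There is $C$ such that for every deep ball $B(x,r)$, every power $\delta\le r$
of $\lambda$, and every real function $v$ on $B(x,Ar)$ we have
\[
\osc(v;B(x,r))^p\le C(r/\delta)^\kappa E_\delta(v;B(x,Ar)).
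\]
\end{proposition}

\begin{proof}
Let $P(n)$ be the least constant such that
\[
\osc(v;B(x,1))^p\le P(n)\,E_{\lambda^{-n}}(v;B(x,A))
\]
for all deep balls $B(x,1)$ and all $v$. It is finite by (E3) and (M2). By
scaling, it is enough to show that $\lambda^{-\kappa n}P(n)$ is bounded.

Suppose that it is not. Then for infinitely many $n$ it exceeds all its
previous values, so that
\begin{equation}\label{eq:record}
P(n-k)\le\lambda^{-\kappa k}P(n),\qquad 0\le k\le n.
\end{equation}
For these $n$ choose a deep ball $B(x_n,1)$ and a function $v_n$ such that
\[
v_n(x_n)=0,\qquad\osc(v_n;B(x_n,1))=1,\qquad
E_{\lambda^{-n}}(v_n;B(x_n,A))\le2/P(n).
\]

Fix $k_0$ such that $A\lambda^{-k_0}\le L^2$, and let $k_0\le k\le n$. For
$z\in B(x_n,3L^2)$ the ball $B(z,\lambda^{-k})$ is deep, and
$B(z,A\lambda^{-k})\subset B(x_n,A)$. Therefore
\[
\osc(v_n;B(z,\lambda^{-k}))^p\le
P(n-k)\,E_{\lambda^{-n}}(v_n;B(z,A\lambda^{-k})).
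\]
Sum this over a $\lambda^{-k}$-separated set, which we split into a bounded
number of $3A\lambda^{-k}$-separated sets. By (E1) and~\eqref{eq:record},
\begin{equation}\label{eq:coarse}
E_{\lambda^{-k}}(v_n;B(x_n,3L^2))\le C\lambda^{-\kappa k},\qquad k_0\le k\le n.
\end{equation}

Pass to a subsequence such that $x_n\to x$ in $X$. There are points
$z_n\in W^u(x)\cap W^s(x_n)$ such that $|z_n-x|\to0$ and $|z_n-x_n|\to0$. For
large $n$ the map $\pi_{z_n,x_n}$ sends $B(z_n,3L)$ into $B(x_n,3L^2)$, and the
image of $B(z_n,L)$ contains $B(x_n,1)$. In particular, $B=B(x,2L)$ lies in
$\bas$, and the function $w_n=v_n\circ\pi_{z_n,x_n}$ has oscillation at least
$1$ on $B$.

By~\eqref{eq:coarse} and (E2), for each small $\delta$ we have
$E_\delta(w_n;B)\le C\delta^\kappa$ for all large $n$. So the functions $w_n$
are uniformly bounded and asymptotically equicontinuous. A subsequence
converges uniformly to a non-constant continuous function $w$, and
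$E_\delta(w;B)\le C\delta^\kappa$ for all small $\delta$. H\"older's inequality
and (M2) give
\[
E^q_\delta(w;B)\le C\,\delta^{\kappa q/p}\,\delta^{-D(1-q/p)}=C.
\]
For the remaining values of $\delta$ the sums have a bounded number of terms.
Thus $w$ is a non-constant $V_q$-function on a ball in $\bas$, which is a
contradiction.
\end{proof}

\section{Extension of holonomies}\label{s:extension}

\subsection{A distortion estimate}

\begin{proposition}\label{pr:koebe}
There is $C$ with the following property. If $B(x,4r)\subset\bas$, and $h$ is
an injective holonomy on $B(x,4r)$ with displacement at most $s$, then
\[
\diam h(B(x,r))\le Cr\max(1,rs)^\kappa.
\]
\end{proposition}

\begin{proof}
Increasing $s$, we may assume that $rs\ge1$. Put $\sigma=\epsilon_0/s\le r$,
and let $\delta$ be the largest power of $\lambda$ not exceeding
$\sigma/(24AL\lambda)$. For every $y\in B(x,2r)$ we have $h=\pi_{y,h(y)}$ on
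$B(y,\sigma)$.

Let $u$ be the function from Proposition~\ref{pr:cutoff}. Define $v$ on the
leaf $W=W^u(h(x))$ as $u\circ h^{-1}$ on the image of $h$, and as zero
elsewhere. We show that $v$ has bounded energy, and that a definite amount of
this energy lies near each point of $h(B(x,r))$.

\emph{The upper bound.} Let $Z\subset W$ be $\delta$-separated. Remove the
points $z$ such that $v$ vanishes on $B(z,\delta)$. For each remaining $z$
choose $y_z\in B(x,2r)$ such that $h(y_z)\in B(z,\delta)$. By (M3), we have
$B(z,\delta)\subset h(B(y_z,2L\delta))$. Hence
\[
\osc(v;B(z,\delta))\le\osc(u;B(y_z,2L\delta)).
\]
If $|y_z-y_{z'}|<2L\delta$, then $|z-z'|<(2L^2+2)\delta$. For a given $z$ this
happens for a bounded number of points $z'$. So $Z$ splits into a bounded
number of subsets on each of which the points $y_z$ are $2L\delta$-separated.
It follows that
\begin{equation}\label{eq:upper}
E_\delta(v;W)\le C.
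\end{equation}

\emph{The lower bound.} The function $v$ vanishes outside $h(B(x,2r))$. This
set has measure $\mu(B(x,2r))\le Cr^H$. By (B3), there is a power $\rho$ of
$\lambda$ such that $r\le\rho\le Cr$ and every deep ball of radius $\rho$ has
larger measure. We claim that, for some constant $K\ge A$,
\begin{equation}\label{eq:lower}
E_\delta(v;B(w,K\rho))\ge c(\delta/\rho)^\kappa
\qquad\text{for all }w\in h(B(x,r)).
\end{equation}

Note that $v(w)=1$. If $B(w,\rho)$ is deep, then it contains a zero of $v$,
and~\eqref{eq:lower} follows from Proposition~\ref{pr:morrey}.

Suppose now that $\Delta(w)<2A\rho$. If $v(w')\ne0$, then $B(w',\sigma/L)$ lies
in the image of $h$, so that $\Delta(w')\ge\sigma/L$. Take the balls
$B(w_i,r_i)$ from Lemma~\ref{l:chain}, and let $m$ be the first index such that
$\Delta(w_m)<\sigma/L$. Then $m\ge1$ and $v(w_m)=0$. Consecutive balls are deep
and intersect, so $\Delta(w_m)\ge\Delta(w_{m-1})/2$. Consequently, for all
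$i\le m$ we have $\Delta(w_i)\ge\sigma/(2L)$, hence $r_i\ge\delta$. All the
balls $B(w_i,Ar_i)$ lie in $B(w,K\rho)$ for a suitable constant $K$. By
Proposition~\ref{pr:morrey} and Lemma~\ref{l:chain},
\begin{align*}
1\le\sum_{i=0}^m\osc(v;B(w_i,r_i))
&\le C\,E_\delta(v;B(w,K\rho))^{1/p}\sum_{i=0}^m(r_i/\delta)^{\kappa/p}\\
&\le C\,E_\delta(v;B(w,K\rho))^{1/p}(\rho/\delta)^{\kappa/p}.
\end{align*}
This proves~\eqref{eq:lower}.

Let $N$ be the size of a maximal $3K\rho$-separated subset of $h(B(x,r))$. By
(E1), \eqref{eq:upper}, and~\eqref{eq:lower}, we have
$N\le C(\rho/\delta)^\kappa\le C(rs)^\kappa$. The set $h(B(x,r))$ is connected,
so its diameter is at most $6K\rho N$.
\end{proof}

\subsection{Admissible domains}

Proposition~\ref{pr:koebe} controls only a part of the domain of $h$, so it
cannot be iterated. We now pass to domains which are controlled entirely.

\begin{defi}
An open subset $\Omega\subset\bas$ of an unstable leaf is \emph{admissible of
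size $t$} if any two of its points are joined by a finite chain of balls
$B(y_i,r_i)$ such that consecutive balls intersect, $B(y_i,4r_i)\subset\Omega$,
and $\sum r_i\le t$.
\end{defi}

An admissible set is connected and bounded. If $h$ is an injective holonomy on
it with displacement at most $s$, then summing Proposition~\ref{pr:koebe} along
chains we get
\begin{equation}\label{eq:whole}
\diam h(\Omega)\le Ct\max(1,ts)^\kappa.
\end{equation}

\begin{lemma}\label{l:domain}
If $\Delta(x)\ge2r$, then there is an admissible set $\Omega(x,r)$ of size $Cr$
such that $B(x,r)\subset\Omega(x,r)\subset B(x,2r)$.
\end{lemma}

\begin{proof}
Put $F_0=\{x\}$ and $F_{j+1}=\bigcup_{y\in F_j}B(y,2^{-j}r)$, and let
$\Omega(x,r)=\bigcup_jF_j$. Suppose that $y\in F_j$ and $y'\in B(y,2^{-j}r)$.
This ball is connected, so $y$ and $y'$ are joined by a bounded number of balls
of radius $2^{-j-3}r$ centered in it. The concentric balls of radius
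$2^{-j-1}r$ lie in $F_{j+2}$. Summing over $j$, we join every point of
$\Omega(x,r)$ to $x$ by a chain of total radius at most $Cr$.
\end{proof}

\begin{proposition}\label{pr:transport}
Let $\Omega$ be admissible, $x\in\Omega$, and $z\in W^s(x)$. Then there is a
holonomy $h$ on $\Omega$ with finite displacement such that $h(x)=z$.
\end{proposition}

\begin{proof}
In this proof the constants may depend on $\Omega$ and $|x-z|$. Let
$R>\max(1,\diam\Omega)$, and put $\tau=\epsilon_0/R$. By (M1) and (M2), there is
a chain $x=x_0,x_1,\ldots,x_m=z$ in $W^s(x)$ with steps less than $\tau$ and
with $m\le CR^D$. Then $L\tau m\le CR^{D-1}$.

By~\eqref{eq:whole}, the image of an injective holonomy on $\Omega$ with
displacement at most $L\tau m$ has diameter at most $CR^{\kappa(D-1)}$. Since
$\kappa(D-1)<1$, we can fix $R$ so large that this is less than $R$.

We define by induction injective holonomies $h_i$ on $\Omega$ with
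$h_i(x)=x_i$ and with displacement at most $L\tau i$. Let $h_0$ be the
identity. If $h_i$ is defined, then $h_i(\Omega)\subset B(x_i,R)$ by the choice
of $R$. The map $\pi_{x_i,x_{i+1}}$ is defined and injective on this ball, and
has displacement at most $L\tau$. Put $h_{i+1}=\pi_{x_i,x_{i+1}}\circ h_i$.
Then $h=h_m$ is the required holonomy.
\end{proof}

\subsection{Global holonomies}

\begin{proposition}\label{pr:basin}
We have $\bas=X$.
\end{proposition}

\begin{proof}
Otherwise $\bas$ has a boundary point, since $X$ is connected. As $\bas$ is a
union of stable leaves, the unstable leaf of this point meets $\bas$. So there
is $w$ such that $0<\Delta(w)<\infty$.

Take the balls $B(w_i,r_i)$ from Lemma~\ref{l:chain}, and let
$e=\lim w_i\notin\bas$. The set $\Omega=\bigcup_i\Omega(w_i,r_i)$ is
admissible, since consecutive sets intersect and $\sum r_i<\infty$. Choose
$z\in W^s(w)\cap\Lambda$. By Proposition~\ref{pr:transport}, there is a
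holonomy from $\Omega$ to $W^u(z)\subset\Lambda$ with finite displacement $s$.

Every point of $f^n(\Omega)$ is then at stable distance at most $\lambda^{-n}s$
from $\Lambda$. For large $n$ the closure of $f^n(\Omega)$ in $X$ is therefore
contained in $\bas$. But it contains $f^n(e)\notin\bas$, which is a
contradiction.
\end{proof}

\begin{theorem}\label{th:complete}
For all $x\in X$ and $z\in W^s(x)$ there is a unique holonomy
$h_{x,z}:W^u(x)\arr W^u(z)$ such that $h_{x,z}(x)=z$. It is a homeomorphism.
\end{theorem}

\begin{proof}
By Proposition~\ref{pr:basin}, the sets $\Omega(x,r)$ are defined for all $r$.
The holonomies on them given by Proposition~\ref{pr:transport} agree by
uniqueness, and define $h_{x,z}$. Its inverse is $h_{z,x}$, again by
uniqueness.
\end{proof}

\section{The splitting and its deck group}\label{s:splitting}

A \emph{splitting} of $(X,f)$ is a covering map $U\times S\arr X$ which maps
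the sets $U\times\{b\}$ and $\{a\}\times S$ bijectively onto unstable and
stable leaves respectively. We use the following result.

\begin{theorem}[Nekrashevych~\cite{N2}]\label{th:nek}
Every splitting of a connected and locally connected Smale space is a Galois
covering with a finitely generated deck group. If this group is virtually
nilpotent, then the Smale space is topologically conjugate to a hyperbolic
infra-nilmanifold automorphism.
\end{theorem}

\subsection{Construction of the splitting}

For $x\in X$ define
\[
\Phi_x:W^u(x)\times W^s(x)\arr X,\qquad\Phi_x(y,z)=h_{x,z}(y).
\]
If $|x-y|\cdot|x-z|<\epsilon_0$, then $\Phi_x(y,z)=\pi_{x,z}(y)$. For a fixed
$y$ the map $z\mapsto h_{x,z}(y)$ from $W^s(x)$ to $W^s(y)$ is continuous,
since near $z_0$ it equals $z\mapsto\pi_{z_0,z}(h_{x,z_0}(y))$. Its inverse is
$z'\mapsto h_{y,z'}(x)$, so it is a homeomorphism.

Fix $o\in X$, and put $U=W^u(o)$, $S=W^s(o)$, and $\Phi=\Phi_o$.

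\begin{proposition}
The map $\Phi:U\times S\arr X$ is a splitting.
\end{proposition}

\begin{proof}
Let $m=(a,b)$ and $x=\Phi(m)$. We have seen that the maps
\[
I_m=\Phi(\,\cdot\,,b):U\arr W^u(x),\qquad J_m=\Phi(a,\,\cdot\,):S\arr W^s(x)
\]
are homeomorphisms. The holonomies $h_{x,J_m(b')}\circ h_{o,b}$ and $h_{o,b'}$
agree at $a$, so they are equal. This means that
\begin{equation}\label{eq:rebase}
\Phi=\Phi_x\circ(I_m\times J_m).
\end{equation}

By (M3), $\Phi$ therefore maps a neighborhood of $m$ homeomorphically onto
\[
\Phi_x\bigl(B(x,\sqrt{\epsilon_0})\times B^s(x,\sqrt{\epsilon_0})\bigr).
\]
This set contains a ball of $X$ around $x$ whose radius does not depend on $x$.
So over every sufficiently small connected open subset of $X$ there is a
continuous section of the local homeomorphism $\Phi$ through each point of the
preimage. Such a subset is evenly covered. Since $X$ is connected, $\Phi$ is a
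covering map onto $X$.
\end{proof}

Denote by $|a-a'|_b$ the distance between $\Phi(a,b)$ and $\Phi(a',b)$, and by
$|b-b'|_a$ the distance between $\Phi(a,b)$ and $\Phi(a,b')$. We write
$\diam_b$ and $\diam_a$ for the corresponding diameters. By~\eqref{eq:rebase}
and (M3), if $|a-a'|_b\,|b-b'|_a<\epsilon_0$, then
\begin{equation}\label{eq:tame}
|a-a'|_{b'}\le L|a-a'|_b,\qquad |b-b'|_{a'}\le L|b-b'|_a.
\end{equation}

\subsection{Growth of the deck group}

\begin{proposition}\label{pr:growth}
The deck group $G$ of $\Phi$ has polynomial growth.
\end{proposition}

\begin{proof}
For $m\in U\times S$ and $x=\Phi(m)$ we call
$I_m^{-1}(\Omega(x,1))\times J_m^{-1}(B^s(x,1))$ the \emph{box} centered at
$m$. By uniqueness of lifts of paths, $G$ preserves the direct product
decomposition. Hence it permutes the boxes.

The boxes form an open covering of a connected space. So a base point
$m_0=(a_0,b_0)$ is joined to its image under each generator of $G$ by a finite
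chain of intersecting boxes. Consequently, for every $n\ge1$ there is a finite
family of boxes $U_i\times S_i$ with centers $(a_i,b_i)$ such that
\begin{itemize}
\item the boxes cover the points $g(m_0)$ for all $g\in G$ of length at most $n$;
\item any two boxes are joined inside the family by a chain of at most $Cn$
boxes.
\end{itemize}
Put $U'=\bigcup U_i$, $S'=\bigcup S_i$, and
\[
R=\max\Bigl(1,\sup_{b\in S'}\diam_bU'\Bigr),\qquad
s=\max\Bigl(1,\sup_{a\in U'}\diam_aS'\Bigr).
\]
Both numbers are finite by~\eqref{eq:tame}, since $U'$ and $S'$ are relatively
compact.

Let $b\in S'$. The map $\Phi(a,b_i)\mapsto\Phi(a,b)$, where $a\in U_i$, is an
injective holonomy on $\Omega(\Phi(a_i,b_i),1)$ with displacement at most $s$.
By~\eqref{eq:whole}, we have $\diam_bU_i\le Cs^\kappa$. Hence
\[
R\le Cns^\kappa.
\]

Let $a\in U'$. Any two points of $S_i$ are joined inside $S_i$ by at most
$CR^D$ steps of size less than $\epsilon_0/R$ in the metric $|\cdot|_{a_i}$. At
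each point $b$ of the chain we have $|a_i-a|_b\le R$. By~\eqref{eq:tame}, each
step has size at most $L\epsilon_0/R$ in the metric $|\cdot|_a$. Hence
$\diam_aS_i\le CR^{D-1}$, and
\[
s\le CnR^{D-1}.
\]
The two inequalities give $R^{1-\kappa(D-1)}\le Cn^{1+\kappa}$. So $R$ and $s$
are bounded by a polynomial in $n$.

Put $\eta=\epsilon_0/(2L)$. By (M2), we can cover $U'$ by at most $C(Rs)^D$ of
its subsets with $\diam_{b_0}\le\eta/s$. We can also cover $S'$ by at most
$C(Rs)^D$ of its subsets with $\diam_{a_0}\le\eta/R$. Suppose that $(a,b)$ and
$(a',b')$ lie in the product of two such subsets. By~\eqref{eq:tame}, both
$|a-a'|_b$ and $|b-b'|_a$ are at most $L\eta<\sqrt{\epsilon_0}$.
By~\eqref{eq:rebase} and (M3), the two points either coincide or have different
images under $\Phi$.

Thus each product contains at most one point of the orbit of $m_0$. Since $G$
acts freely, it has at most $C(Rs)^{2D}$ elements of length at most $n$.
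\end{proof}

A finitely generated group of polynomial growth is virtually nilpotent, by
M.~Gromov's theorem~\cite{Gr}. Theorem~\ref{th:nek} now finishes the proof of
Theorem~\ref{th:quant}, and hence of Theorem~\ref{th:main}.

\section{Examples and applications}\label{s:examples}

\subsection{Conformal dimension}

\begin{lemma}\label{l:confdim}
The exponent $p_1(O)$ is not greater than the conformal dimension of $O$.
\end{lemma}

\begin{proof}
Let $\phi$ be a quasisymmetric embedding of a ball $B\subset O$ into an Ahlfors
$Q$-regular space. For a $\delta$-separated set $Z\subset B$ put
$r_z=\diam\phi(B\cap B(z,\delta))$. By quasisymmetry, the balls of radii $cr_z$
centered at the points $\phi(z)$ are disjoint. They lie in a fixed bounded set,
so $\sum r_z^Q\le C$. Hence compositions of $\phi$ with Lipschitz functions are
$V_Q$-functions. They separate the points of $B$.
\end{proof}

If $O$ has more than one point, then $1\le p_0\le p_1$. So the lemma proves
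case (2) of Theorem~\ref{th:cases}. Case (1) follows from it and the next
proposition.

\begin{proposition}\label{pr:manifold}
If $O$ is a topological $d$-manifold, $d\ge1$, and $p_1(O)\le d$, then
$p_0(O)=p_1(O)=d$.
\end{proposition}

Its proof requires some care with the quantifiers in the definitions, since the
two exponents may be realized on different balls. We only need the following
form of it, which we prove directly: \emph{for all $q<d$ and all $p>d$ close
enough to $d$, conditions {\rm(a)} and {\rm(b)} of Theorem~\ref{th:quant} hold
on some ball in $O$.} The proposition itself follows at the end of the proof.

\begin{proof}
Let $p>d$ be so close to $d$ that the number $t$ defined by $1/t+(d-1)/p=1$ is
greater than $q$. Choose a ball $B\subset O$ on which (a) holds. Suppose that
$v$ is a non-constant $V_q$-function on a ball contained in $B$.

In a convex chart take a segment at whose ends $v$ has different values. A thin
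box around it is an embedded cube $F=[0,1]^d$ such that the maximum of $v$ on
the face $x_1=0$ is less than its minimum on the face $x_1=1$. Approximate the
coordinates $x_2,\ldots,x_d$ within $1/4$ by $V_p$-functions $w_2,\ldots,w_d$.
By the Poincar\'e--Miranda theorem, the image of
$(v,w_2,\ldots,w_d):F\arr\R^d$ contains a non-degenerate box.

On the other hand, cover $F$ by the $\delta$-balls centered in a maximal
$\delta$-separated set. By H\"older's inequality, the volume of the image is at
most
\[
E^t_\delta(v;F)^{1/t}\prod_{i=2}^dE^p_\delta(w_i;F)^{1/p}.
\]
This tends to zero by~\eqref{eq:decay}, which is a contradiction. So (b) holds
on $B$.

If $q$ and $p$ are close to $d$, then (c) holds too, and Theorem~\ref{th:quant}
applies. By Proposition~\ref{pr:basin} and (B1), condition (b) then holds on all
unstable leaves. Hence $p_0(O)\ge q$ for all $q<d$.
\end{proof}

\subsection{Loewner spaces}

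Let us prove case (3) of Theorem~\ref{th:cases}. We use a standard modulus
argument, compare~\cite{Ty}. Identify $O$ with an open subset of the Loewner
space $Y$. We have $p_1\le Q$ by Lemma~\ref{l:confdim}. It remains to show that
a $V_q$-function $v$ with $q<Q$ is locally constant.

Let $B$ be a ball whose closure lies in the domain of $v$. Let $Z\subset B$ be
a maximal $\delta$-separated set, and let $r_z$ be the diameter of
$B(z,\delta)$ in the metric of $Y$. Put
\[
g_\delta=\sum_{z\in Z}r_z^{-1}\osc(v;B(z,\delta))\,\mathbf 1_{B(z,2\delta)}.
\]
By quasisymmetry, $B(z,2\delta)$ has measure at most $Cr_z^Q$ in $Y$. These
balls have bounded overlap, so $\int g_\delta^Q\to0$ by~\eqref{eq:decay}.

Again by quasisymmetry, a curve which meets $B(z,\delta)$ and leaves
$B(z,2\delta)$ has length at least $cr_z$ inside $B(z,2\delta)$, measured in
$Y$. Fix $\eta>0$. For all small $\delta$ we get
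$\int_\gamma g_\delta\ge c\eta$ for every rectifiable curve $\gamma\subset B$
with $\osc(v;\gamma)\ge\eta$. So the family of curves in $B$ on which $v$ is
not constant has $Q$-modulus zero. In other words, $0$ is a $Q$-weak upper
gradient of $v$ in $B$.

A complete Ahlfors $Q$-regular $Q$-Loewner space supports a weak
$(1,Q)$-Poincar\'e inequality~\cite{HK}. Hence $v$ is locally constant.

\begin{proof}[Proof of Corollary~\ref{cor:fractal}]
Replacing $f$ by $f^{-1}$ if necessary, we may assume that the leaf is
unstable. Leaves of an infra-nilmanifold automorphism are manifolds, while no
non-empty open subset of the listed spaces is a manifold. So it is enough to
show that Theorem~\ref{th:main} applies. Boundaries of Bourdon buildings are
quasisymmetric to Ahlfors regular Loewner spaces~\cite{BP}, so they are covered
by case (3).

The carpet and the sponge have the combinatorial Loewner property, which is a
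quasisymmetry invariant~\cite{BoK1}. Its exponent $Q$ is the conformal
dimension~\cite{CP}. Thus $p_1\le Q$. We use the following consequence of the
property. Fix two disjoint non-degenerate continua, and cover the space by
$\delta$-balls centered in a maximal $\delta$-separated set. Give the balls
non-negative weights so that every curve joining the continua meets balls of
total weight at least $1$. Then the sum of the $Q$th powers of the weights is
bounded away from zero as $\delta\to0$.

Let $v$ be a $V_q$-function, $q<Q$. Suppose that it is not constant on a small
copy $F$ of the carpet or the sponge contained in its domain. Choose two
non-degenerate continua in $F$ with disjoint $v$-images. Then a fixed multiple
of the weights $\osc(v;F\cap B(z,\delta))$ satisfies the above condition. This
contradicts~\eqref{eq:decay}. Every point has arbitrarily small neighborhoods
which are finite unions of copies containing it. Hence $v$ is locally constant,
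and $p_0\ge Q$.
\end{proof}

\subsection{Mean distortion}

It remains to prove case (4) of Theorem~\ref{th:cases}. By
Proposition~\ref{pr:manifold}, it is enough to show that $p_1(O)\le d$. Let
$p>d$, let $B$ be a ball whose closure lies in $O$, and let $v$ be a $C^1$
function on $O$ with bounded gradient. Denote the integrand in (4) by $K_n$.

Choose $r_0$ such that the Riemannian balls of radius $r_0$ in the unstable
leaves are uniformly bi-Lipschitz to a Euclidean ball. Choose $\delta_0$ such
that each ball $B(x,\delta_0)$ lies in the Riemannian $r_0$-ball centered at
$x$.

Let $\lambda^{-n-1}\delta_0<\delta\le\lambda^{-n}\delta_0$, and let
$Z\subset B$ be $\delta$-separated. The Riemannian $r_0$-balls centered at the
points of $f^n(Z)$ have bounded overlap, and for large $n$ they lie in
$f^n(O)$. Apply the classical Morrey inequality to $v\circ f^{-n}$ on each of
them. We get
\[
\sum_{z\in Z}\osc(v;B(z,\delta))^p
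\le C\int_{f^n(O)}|\nabla(v\circ f^{-n})|^p
\le C\int_O K_n\,\bigl\|(Df^n|_{E^u})^{-1}\bigr\|^{p-d}.
\]
The last factor decays exponentially, while $\int_OK_n$ grows subexponentially.
So $v$ is a $V_p$-function on $B$. Such functions separate points, hence
$p_1(O)\le d$.

\end{document}
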